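# The isometries of Wasserstein spaces over geodesic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a complete separable geodesic space and let $1<p<\infty$. We determine all isometries of the Wasserstein space $\mathcal W_p(X)$. They are all induced by isometries of $X$, unless $p=2$ and $X$ splits off a line. In that case, for $X\ne\mathbb R$, the only additional isometries are generated by rotations about the barycentre in the Hilbert factor of $X$. We also show that $\mathcal W_p(X)$ determines $X$ among geodesic spaces. No curvature, dimension, local compactness or non-branching assumption is made. This settles, for all geodesic spaces, rigidity questions of Kloeckner and of Bertrand and Kloeckner.

## 1. Introduction

Throughout, $1<p<\infty$ and isometries are bijective. The space $\mathcal W_p(X)$ consists of the Borel probability measures on $X$ with finite $p$-th moment, with the transport distance $W_p$. It is called *rigid* if each of its isometries is the push-forward $j_\#$ by an isometry $j$ of $X$.

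Kloeckner [K] classified the isometries of $\mathcal W_2(\mathbb R^n)$ and found that this space is not rigid. For $n=1$ there are even *exotic* isometries, which send some measure to a measure not congruent to it. He asked whether other Polish or Hadamard spaces give exotic or non-trivial isometries, and whether isometries must preserve Dirac masses [K, Questions 1 and 2]. Bertrand and Kloeckner [BK] asked whether $\mathcal W_2(X)$ determines $X$.

Some hypothesis is necessary. Gehér, Titkos and Virosztek found isometries that do not preserve Dirac masses for $\mathcal W_1([0,1])$, and for each $p>1$ over a compact non-geodesic space [GTV1, GTV2].

### Previous results

For geodesic spaces, the answers were known in special classes.

- Bertrand and Kloeckner [BK] proved rigidity for $p=2$ over locally compact, geodesically complete, negatively curved CAT(0) spaces. They also recovered the base from $\mathcal W_2$ among geodesically complete spaces, one of which is locally compact.
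- Gehér, Titkos and Virosztek treated compact intervals, the line, Hilbert spaces, tori and spheres [GTV1–3].
- Santos-Rodríguez [S] proved rigidity for closed positively curved manifolds when $p=2$, and for compact rank one symmetric spaces when $p>1$. He proved that Dirac masses are preserved over compact non-branching spaces with good transport behaviour.
- Che, Galaz-García, Kerin and Santos-Rodríguez [CGKS] treated rays and certain half-cylinders and suspensions. They showed that a Hilbert factor destroys rigidity when $p=2$.
- The plane with the maximum norm is treated in [BKTV], which poses the problem for general normed spaces. Sufficiently smooth norms on $\mathbb R^n$ with $p\neq2$, and $\ell_q$-norms with $q>2$ and $p=2$, are treated in [BSTV].
- The closest result is the recent classification for $p=2$ over complete Riemannian manifolds [R]. There, rigidity holds exactly when there is no Euclidean de Rham factor.

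### New results

Every complete metric space has a unique decomposition $X=H\times Z$, with the $\ell^2$ product metric, in which $H$ is a Hilbert space and $Z$ has no factor isometric to $\mathbb R$ [FLS, Theorem 1.1]. For $R\in O(H)$, let $\Phi_R(\mu)$ be the image of $\mu$ under
$$(h,z)\mapsto\big(h_\mu+R(h-h_\mu),\,z\big),$$
where $h_\mu$ is the barycentre of the $H$-marginal of $\mu$. This is an isometry of $\mathcal W_2(X)$ [K, GTV2, CGKS], because for every coupling of $\mu$ and $\nu$,
$$\int|h-h'|^2=|h_\mu-h_\nu|^2+\int|(h-h_\mu)-(h'-h_\nu)|^2.$$

By an *interval* we mean a space isometric to a closed convex subset of $\mathbb R$.

**Theorem A.** *Let $X,Y$ be complete separable geodesic spaces, with $X$ not an interval. Let $\Phi:\mathcal W_p(X)\to\mathcal W_p(Y)$ be an isometry. Then there is a unique isometry $j:X\to Y$ with $\Phi\delta_x=\delta_{j(x)}$ for all $x$. Moreover:*

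1. *if $p\ne2$, then $\Phi=j_\#$;*
2. *if $p=2$, then $\Phi=j_\#\circ\Phi_R$ for a unique $R\in O(H)$.*

Together with the known results for intervals, this gives the following.

**Corollary B.** *Let $X,Y$ be any complete separable geodesic spaces.*

1. *$\mathcal W_p(X)$ is rigid if and only if $p\neq2$ or $X$ has no factor isometric to $\mathbb R$.*
2. *If $\mathcal W_p(X)$ and $\mathcal W_p(Y)$ are isometric, then so are $X$ and $Y$.*
3. *Every isometry of $\mathcal W_2(X)$ preserves the set of Dirac masses. Exotic isometries exist only for $X=\mathbb R$.*

This covers all separable Banach spaces and all complete separable CAT(0) spaces. It also covers finite-dimensional Alexandrov and RCD spaces, and complete Finsler and sub-Riemannian manifolds. For $p\neq2$ it is new even for general Riemannian manifolds.

### Method

Our argument has parallels with the proof of Foertsch and Lytchak's metric de Rham theorem [FL, Corollary 1.2 and Section 8]. They compare two product structures on one space by passing to extremal subsets. These subsets are defined metrically, so they are compatible with both structures, and on the smallest ones the comparison becomes linear algebra. A mismatch between the two structures then forces the parallelogram law, and hence a Euclidean factor.

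In Sections 3–5 we compare the two *convex* structures that $\Phi$ places on one Wasserstein space, using sets of minimizers that are single segments. In Section 6, in the spirit of [FL], we compare two *product* structures on the space $X\times X$ of two-point measures with fixed weights.

Several other ingredients have precedents. The order of the steps (Dirac masses, two-point measures, a Radon-type inversion) follows [K, BK]. Convexity of $W_p^p$ was applied to this problem in [S]. Lemma 3.1 adapts the variational principles of [BP, DGZ], and the bilinear form of Section 6 is Schoenberg's classical construction. We use the basic facts of optimal transport [V] freely.

**Notation.** All base spaces are complete, separable and geodesic. Put
$$c=d^p,\qquad T=W_p^p,\qquad f_{xy}=c(x,\cdot)-c(y,\cdot).$$
For measures, the words *convex*, *affine* and *segment* refer to mixtures $(1-s)\mu+s\nu$. The function $T(\rho,\cdot)$ is convex, and it is affine when $\rho$ is a Dirac mass. We write $\Delta_2$ for the set of measures supported on at most two points. If $\mu_n\to\mu$, then every point of $\operatorname{supp}\mu$ is a limit of points of $\operatorname{supp}\mu_n$.

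## 2. Spaces that are not intervals

**Lemma 2.1.** *Let $g:X\to\mathbb R$ be continuous. If $g$ is injective on $B(x,2r)$, then $B(x,r)$ is isometric to a connected subset of $\mathbb R$. If $g$ is injective on $X$, then $X$ is an interval.*

*Proof.* Geodesics between points of $B(x,r)$ stay in $B(x,2r)$. Suppose $u,v,w\in B(x,r)$ and $g(u)<g(v)<g(w)$. A geodesic from $u$ to $w$ takes the value $g(v)$, so it passes through $v$. Thus distances are additive along the order defined by $g$, and the connected set $B(x,r)$ embeds isometrically in $\mathbb R$. The second assertion is proved in the same way. ∎

Let $z\neq z'$ and $g=f_{zz'}$. By the triangle inequality, a geodesic from a point of $\{g>0\}$ to $z'$ stays in $\{g>0\}$. Likewise, a geodesic from a point of $\{g\le0\}$ to $z$ stays in $\{g\le0\}$.

Suppose $g(x)>0$, so that $D=d(x,z)>D'=d(x,z')$. Then for all $w\in X$ and $0<s\le D$,
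$$g(w)\le d(w,z)^p-\big(D'-d(x,w)\big)_+^p,\qquad (D-s)^p-(D'-s)_+^p<g(x).\tag{2.1}$$
The first inequality is the triangle inequality, and the second follows by differentiating in $s$. In particular $g<g(x)$ at all other points of a geodesic from $x$ to $z$.

**Lemma 2.2.** *Suppose $X$ is not an interval and $z\ne z'$. After possibly interchanging $z$ and $z'$, there are $x,y\in X$ such that, with $g=f_{zz'}$,*
$$g(x)>0,\qquad g(y)\ne g(x),\qquad c(y,z)=c(x,y)+c(x,z).$$

*Proof.* Put $k(x,y)=c(y,z)-c(x,y)-c(x,z)$.

Suppose first that $g(x_0)=g(y_0)>0$ with $x_0\neq y_0$. Label these points so that $d(y_0,z)\le d(x_0,z)$. Then $k(x_0,y_0)<0$. Join $y_0$ to $x_0$ by a path in $\{g>0\}$, and choose $\eta>0$ smaller than the minimum of $g$ on this path. Let $x_1$ be the first point with $g=\eta$ on a geodesic from $x_0$ to $z$.

Move $x$ from $x_0$ to $x_1$, keeping $y=y_0$. Then move $y$ along the path to $x_0$, keeping $x=x_1$. Except at the initial moment, $0<g(x)<g(y)$. At the end $k(x_1,x_0)>0$, since $x_1$ lies strictly between $x_0$ and $z$ and $p>1$. So $k$ vanishes along the way, as required.

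If $g$ is not injective on $\{g<0\}$, interchange $z$ and $z'$ and argue as above.

It remains to treat the case in which $g$ is injective on both $\{g>0\}$ and $\{g<0\}$. Let $m$ be the midpoint of a geodesic $[z,z']$. By Lemma 2.1 there is $q\ne m$ with $g(q)=0$. A geodesic from $q$ to $z$ takes every value in $[g(z),0)$. By injectivity it contains $[z,m)$, and hence $m$. Therefore $k(m,q)>0$.

Choose $x\in(m,z']$ so close to $m$ that $k(x,q)>0$. Since $k(x,z)<0$, some $y$ on the geodesic from $q$ to $z$ has $k(x,y)=0$. Finally, $g(y)\le0<g(x)$. ∎

**Lemma 2.3.** *If $X$ is not an interval, any two points of $\{(x,y)\in X^2:x\ne y\}$ are joined by a Lipschitz path in this set.*

*Proof.* Write $\sim$ for being so joined. Let $u,v,w$ be distinct, with $u$ not metrically between $v$ and $w$. Moving along a geodesic gives $(u,v)\sim(u,w)$ and $(v,u)\sim(w,u)$.

Among three distinct points, at most one is between the other two. Hence any two pairs with a common point are equivalent up to order, and therefore so are any two pairs.

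The points $x,y,z$ of Lemma 2.2 are distinct, and none is between the other two. Thus $(x,y)\sim(x,z)\sim(y,z)\sim(y,x)$, so the order is immaterial. ∎

## 3. Extremal segments

Fix $o\in X$ and put $\|\varphi\|=\sup|\varphi|/(1+c(o,\cdot))$. Let $\mathcal U$ be the closure, in this norm, of the finite nonnegative combinations of the functions $c(q,\cdot)$, $q\in X$. It is a complete metric space of nonnegative continuous functions.

Given $t\in(0,1)$ and $\varphi\in\mathcal U$, put $A_0=t^{1-p}$, $A_1=(1-t)^{1-p}$, and
$$e_{a,b}(w)=A_0\,c(a,w)+A_1\,c(w,b)+\varphi(w),\qquad m_\varphi(a,b)=\inf e_{a,b}.$$
A *$\delta$-minimizer* is a point at which $e_{a,b}<m_\varphi(a,b)+\delta$. Such points stay in a bounded set, locally uniformly in the parameters. Hence $m_\varphi(a,b)$ is continuous in $(\varphi,a,b)$. Also $0\le m_\varphi(a,b)\le C_\varphi(1+c(o,a)+c(o,b))$.

On the set $\{r,s\ge0,\ r+s\ge L\}$, the function $A_0r^p+A_1s^p$ has minimum $L^p$, attained only at $(tL,(1-t)L)$. Thus $m_0=c$. Moreover, every $\delta$-minimizer $w$ of $e_{a,b}$ satisfies
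$$d(a,w)=t\,d(a,b)+o(1),\qquad d(w,b)=(1-t)\,d(a,b)+o(1)\tag{3.1}$$
as $\|\varphi\|,\delta\to0$, uniformly for $a,b$ in bounded sets.

For $\alpha,\beta\in\mathcal W_p(X)$ define
$$F_{\alpha,\beta}(\sigma)=A_0\,T(\alpha,\sigma)+A_1\,T(\sigma,\beta)+\int\varphi\,d\sigma .$$
Then
$$\inf F_{\alpha,\beta}=\inf_\pi\int m_\varphi\,d\pi,\tag{3.2}$$
where $\pi$ ranges over the couplings of $\alpha$ and $\beta$. The inequality $\ge$ follows by gluing optimal couplings. For $\le$, let $w(a,b)$ be the first $\delta$-minimizer in a fixed dense sequence of $X$. This is a Borel map, and $F_{\alpha,\beta}(w_\#\pi)\le\int m_\varphi\,d\pi+\delta$.

**Lemma 3.1.** *Let $t\in(0,1)$, let $b_1\ne b_2$, and suppose $f_{a_1a_2}(b_1)=f_{a_1a_2}(b_2)\ne0$. Then there are points $\tilde b_j$ arbitrarily close to $b_j$, an arbitrarily small $\varphi\in\mathcal U$, and minimizers $w_{ij}$ of $e_{a_i,\tilde b_j}$ with the following properties. For all probability measures $\alpha=\sum\alpha_i\delta_{a_i}$ and $\beta=\sum\beta_j\delta_{\tilde b_j}$:*

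1. *$\inf F_{\alpha,\beta}=\iint m_\varphi\,d\alpha\,d\beta$.*
2. *The minimizers of $F_{\alpha,\beta}$ form the possibly degenerate segment*
$$\Lambda=\Big\{\sum\pi_{ij}\delta_{w_{ij}}:\ \pi_{ij}\ge0,\ \sum_j\pi_{ij}=\alpha_i,\ \sum_i\pi_{ij}=\beta_j\Big\}.$$
3. *Along every minimizing sequence for $F_{\alpha,\beta}$, the distance to $\Lambda$ tends to zero.*

*Proof.* Relabel so that $d(a_1,b_j)>d(a_2,b_j)$ for both $j$. Put $P_\varphi(b)=m_\varphi(a_1,b)-m_\varphi(a_2,b)$.

*Step 1: lowering $P_\varphi$.* We claim that there are open neighbourhoods $N_j$ of $b_j$ and $N$ of $0\in\mathcal U$, and constants $\kappa,r_0>0$, with the following property. For $b\in N_1\cup N_2$, $\varphi\in N$ and $0<r\le r_0$, the function $P_\varphi$ takes every value in $[P_\varphi(b)-\kappa r,P_\varphi(b)]$ within distance $r$ of $b$.

Fix $j$ and choose
$$(1-t)\,d(a_2,b_j)<L_2<L_1<(1-t)\,d(a_1,b_j).$$
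By (3.1), if $N_j,N,r_0,\delta$ are small, then for every $b^*$ within $r_0$ of $N_j$:

- the $\delta$-minimizers of $e_{a_1,b^*}$ are farther than $L_1+r_0$ from $b^*$;
- the $\delta$-minimizers of $e_{a_2,b^*}$ are closer than $L_2-r_0$ to $b^*$.

Move $b$ a distance $r$ along a geodesic towards a $\delta$-minimizer of $e_{a_1,b}$, arriving at $b'$. Then
$$m_\varphi(a_1,b')\le m_\varphi(a_1,b)+\delta-pA_1L_1^{p-1}r,\qquad m_\varphi(a_2,b)\le m_\varphi(a_2,b')+pA_1L_2^{p-1}r.$$
Choose $\kappa$ with $2\kappa\le pA_1(L_1^{p-1}-L_2^{p-1})$ for both $j$, and take $\delta\le\kappa r$. Then $P_\varphi(b')\le P_\varphi(b)-\kappa r$. The intermediate value theorem proves the claim.

*Step 2: making the minimizers unique.* The set
$$\mathcal E=\{(u_1,u_2,\varphi)\in N_1\times N_2\times N:\ P_\varphi(u_1)=P_\varphi(u_2)\}$$
contains $(b_1,b_2,0)$. It is closed in an open subset of a complete metric space, so it is a Baire space.

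Let $O_{ijn}\subset\mathcal E$ be the set on which, for some $\delta>0$, the $\delta$-minimizers of $e_{a_i,u_j}$ form a set of diameter less than $1/n$. It is open, because the $\delta/2$-minimizers for nearby parameters are $\delta$-minimizers for the given ones.

To see that $O_{ijn}$ is dense, start at any point of $\mathcal E$, take $r$ small, and make three changes.

- Move $u_j$ by at most $r$, so that $P_\varphi(u_j)$ drops by $\kappa r/2$.
- Take an $\varepsilon^2$-minimizer $w_0$ of $e_{a_i,u_j}$, and add $\varepsilon c(w_0,\cdot)$ to $\varphi$. Every $\varepsilon^2$-minimizer $w$ of the new function has $c(w_0,w)\le2\varepsilon$. For small $\varepsilon$ this gives the diameter bound, and we still have $0<P_\varphi(u_{3-j})-P_\varphi(u_j)<\kappa r$.
- Move $u_{3-j}$ by at most $r$ to restore equality. This does not change $e_{a_i,u_j}$.

By Baire's theorem, there is $(\tilde b_1,\tilde b_2,\varphi)\in\bigcap O_{ijn}$ arbitrarily close to $(b_1,b_2,0)$. Write $e_{ij}=e_{a_i,\tilde b_j}$ and $m_{ij}=\inf e_{ij}$. Since $X$ is complete, every minimizing sequence of $e_{ij}$ converges to a single point $w_{ij}$. By the definition of $\mathcal E$, we have $m_{11}+m_{22}=m_{12}+m_{21}$.

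*Step 3: passing to measures.* Given $\sigma$, glue optimal couplings from $\alpha$ to $\sigma$ and from $\sigma$ to $\beta$. This writes $\sigma=\sum\sigma_{ij}$, where the masses $\pi_{ij}$ of the $\sigma_{ij}$ have marginals $(\alpha_i)$ and $(\beta_j)$, and
$$F_{\alpha,\beta}(\sigma)=\sum\pi_{ij}m_{ij}+\sum\int(e_{ij}-m_{ij})\,d\sigma_{ij}.$$
By Step 2, the first sum always equals $\sum\alpha_i\beta_jm_{ij}$. The second sum is nonnegative and vanishes only if $\sigma\in\Lambda$. Conversely, the obvious couplings show that $F_{\alpha,\beta}\le\sum\alpha_i\beta_jm_{ij}$ on $\Lambda$. This proves (1) and (2).

The function $e_{ij}-m_{ij}$ is bounded away from zero outside each neighbourhood of $w_{ij}$, and it grows at least like $c(w_{ij},\cdot)$. So for each $\eta>0$ there is $C$ with $c(w_{ij},\cdot)\le\eta+C(e_{ij}-m_{ij})$. Hence
$$T\Big(\sigma,\sum\pi_{ij}\delta_{w_{ij}}\Big)\le\eta+C\big(F_{\alpha,\beta}(\sigma)-\inf F_{\alpha,\beta}\big),$$
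which proves (3). ∎

On these extremal sets the two convex structures agree.

**Lemma 3.2.** *Every isometry $\Phi:\mathcal W_p(X)\to\mathcal W_p(Y)$ is affine on each segment $\Lambda$ of Lemma 3.1.*

*Proof.* Assume $\Lambda$ is not a point. For every $\rho$, the function $T(\rho,\Phi^{-1}\,\cdot)=T(\Phi\rho,\cdot)$ is convex on $\mathcal W_p(Y)$. The functional $F_{\alpha,\beta}$ is a pointwise limit of nonnegative combinations of functions $T(\rho,\cdot)$. So $F_{\alpha,\beta}\circ\Phi^{-1}$ is convex, and its set of minimizers $\Phi(\Lambda)$ is convex. Being homeomorphic to $[0,1]$, this set contains no triangle. It is therefore a segment.

Parametrize $\Lambda$ affinely as $(\sigma_r)_{r\in[0,1]}$. There is an increasing homeomorphism $s\mapsto r(s)$ of $[0,1]$ with
$$\Phi\sigma_{r(s)}=(1-s)\Phi\sigma_0+s\Phi\sigma_1.$$

By finite-dimensional linear programming duality, $T(\sigma_r,\sigma_{r'})$ is the maximum of finitely many affine functions of $(r,r')$. It is symmetric and vanishes exactly on the diagonal. An affine function that is active at an interior point of the diagonal is nonpositive on the diagonal, so it vanishes on the whole diagonal. Near such a point we therefore have $T(\sigma_r,\sigma_{r'})=k|r-r'|$ with $k>0$.

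Fix $s_0\in(0,1)$. For $r'$ near $r(s_0)$, it follows that $s\mapsto|r(s)-r'|$ is convex near $s_0$. Taking $r'$ on either side of $r(s_0)$ shows that $r(s)$ is both convex and concave near $s_0$. Hence $r(s)=s$. ∎

## 4. Dirac masses are preserved

**Lemma 4.1.** *Let $\tau\in\mathcal W_p(X)$ and $w_1,\dots,w_n\in X$. Let $\xi\in[-1,1]^n$ satisfy $\sum\xi_k=0$. Suppose that*
$$h(\pi)=T\Big(\tau,\sum\pi_k\delta_{w_k}\Big)$$
*is affine on every segment parallel to $\xi$ in the open probability simplex. Then*
$$\sum_k\xi_k\,\delta_{f_{zz'}(w_k)}=0\qquad\text{for all }z,z'\in\operatorname{supp}\tau.$$

*Proof.* The function $h$ is convex. Any mollification of $h$ has a positive semidefinite Hessian whose quadratic form vanishes at $\xi$, so the Hessian annihilates $\xi$. Consequently the slope $\partial_\xi h$ equals a single constant $K$ throughout the open simplex.

Fix $z,z'\in\operatorname{supp}\tau$ and $r\in\mathbb R$. Put
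$$\psi_k=\min\{c(z,w_k),\,c(z',w_k)+r\},\qquad \chi=\min_k\big(c(\cdot,w_k)-\psi_k\big),$$
$$s_k=c(\cdot,w_k)-\psi_k-\chi\ \ge0.$$
Each $s_k$ vanishes at $z$ or at $z'$. Since all $s_k\ge0$,
$$h(\pi)\ge\ell(\pi):=\psi\cdot\pi+\int\chi\,d\tau\qquad\text{for all }\pi.$$

Let $\delta>0$. Each set $\{s_k<\delta\}$ has positive $\tau$-measure. So for small $\eta>0$ there are measures $\tau_k$ of mass $\eta$, concentrated on $\{s_k<\delta\}$, with $\sum\tau_k\le\tau$. Transport $\tau_k$ to $w_k$. Transport the remaining mass at each point to the first $w_k$ for which $s_k$ vanishes at that point. The resulting weights satisfy $\pi_k\ge\eta$ and $h(\pi)\le\ell(\pi)+n\eta\delta$.

The inequality $h\ge\ell$ at the two points $\pi\pm\frac\eta2\xi$ now gives $|K-\psi\cdot\xi|\le2n\delta$. Thus $\psi\cdot\xi=K$ for every $r$. Since $\psi_k=c(z',w_k)+\min\{f_{zz'}(w_k),r\}$, the function
$$r\mapsto\sum\xi_k\min\{f_{zz'}(w_k),r\}$$
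is constant. Taking its second distributional derivative proves the lemma. ∎

**Proposition 4.2.** *If $X$ is not an interval, every isometry $\Phi:\mathcal W_p(X)\to\mathcal W_p(Y)$ maps the Dirac masses onto the Dirac masses.*

*Proof.* Let $q\in Y$ and $\tau=\Phi^{-1}\delta_q$. Suppose that $\operatorname{supp}\tau$ contains two points $z\ne z'$, and take $x,y,g$ from Lemma 2.2. Then
$$f_{xy}(x)=-c(x,y)=f_{xy}(z)\neq0.$$
So Lemma 3.1 applies with $(a_1,a_2,b_1,b_2)=(x,y,x,z)$.

First fix $t$ so small that $|g-g(x)|$ is bounded away from zero on $B(y,2t\,d(x,y))$. Then let the perturbation in Lemma 3.1 tend to zero. By (3.1), $w_{11}\to x$, and $w_{21}$ eventually lies in that ball. By (3.1) and (2.1), $\limsup g(w_{12})<g(x)$. For a small enough perturbation we therefore have
$$g(w_{11})\notin\{g(w_{12}),\,g(w_{21})\}.\tag{4.1}$$

By Lemma 3.2, the function $T(\tau,\sigma)=\int c(q,\cdot)\,d\Phi\sigma$ is affine on each segment $\Lambda$. As the weights of $\alpha$ and $\beta$ vary, the corresponding segments of matrices $(\pi_{ij})$ run through all maximal segments of the simplex in the direction
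$$\xi_{11}=\xi_{22}=1,\qquad \xi_{12}=\xi_{21}=-1.$$
Lemma 4.1 gives $\delta_{g(w_{11})}+\delta_{g(w_{22})}=\delta_{g(w_{12})}+\delta_{g(w_{21})}$, contradicting (4.1). Thus $\Phi^{-1}$ sends Dirac masses to Dirac masses.

To apply the same argument to $\Phi$, we must check that $Y$ is not an interval. Take any $x,y,z$ as in Lemma 2.2. Both matchings between $\frac12(\delta_x+\delta_y)$ and $\frac12(\delta_x+\delta_z)$ are optimal. They give distinct geodesics in $\mathcal W_p(X)$, since only one of them keeps an atom at $x$ at intermediate times. Over an interval, however, quantile functions embed $\mathcal W_p$ isometrically in the strictly convex space $L^p(0,1)$, so geodesics are unique. ∎

Proposition 4.2 provides the isometry $j$ of Theorem A. After composing with $j_\#^{-1}$, we may assume:

> **For the rest of the proof, $X=Y$ is not an interval and $\Phi$ fixes every Dirac mass.**

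It follows that
$$\int\varphi\,d\Phi\sigma=\int\varphi\,d\sigma\quad(\varphi\in\mathcal U),\qquad F_{\Phi\alpha,\Phi\beta}\circ\Phi=F_{\alpha,\beta}.\tag{4.2}$$

## 5. Two-point measures are preserved

**Lemma 5.1.** *Let $\alpha$ have support $\{a_1,a_2\}$. Suppose that $x\ne\tilde x$ and $f_{a_1a_2}(x)=f_{a_1a_2}(\tilde x)\ne0$. Then $d(x,\cdot)$ takes at most two values on $\operatorname{supp}\Phi\alpha$.*

*Proof.* Suppose $v_1,v_2,v_3\in\operatorname{supp}\Phi\alpha$ have distinct distances from $x$. We shall produce a two-dimensional family of minimizers where Lemma 3.1 allows only a segment.

Put $\beta=(1-\lambda)\delta_x+\lambda\delta_{\tilde x}$. For small $\lambda>0$, the support of $\Phi\beta$ contains a point $x'$ so close to $x$ that the distances $d(x',v_k)$ are distinct. Since $\Phi\beta$ is not a Dirac mass, its support contains another point $x''$.

Choose $t$ close to $1$, and then $\eta>0$ small, so that the numbers $\rho_k=(1-t)d(x',v_k)$ are more than $3\eta$ apart and
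$$\rho_k+3\eta<d(x',x'')-(1-t)\,d(x'',v_l)\qquad\text{for all }k,l.$$
Let $\chi_k:X\to[0,1]$ be continuous, equal to $1$ where $|d(x',\cdot)-\rho_k|\le\eta$, and equal to $0$ where $|d(x',\cdot)-\rho_k|\ge2\eta$.

By (3.1), there are balls $V_l,U',U''$ about $v_l,x',x''$ such that, for all small $\varphi$ and $\delta$, every $\delta$-minimizer $w$ of $e_{v,u}$ satisfies
$$\chi_k(w)=\begin{cases}\mathbf 1_{k=l}&\text{if }(v,u)\in V_l\times U',\\ 0&\text{if }(v,u)\in V_l\times U''.\end{cases}\tag{5.1}$$

Apply Lemma 3.1 with $(b_1,b_2)=(x,\tilde x)$. Let $\tilde\beta$ be the perturbed measure with the same weights as $\beta$. Put $\alpha'=\Phi\alpha$ and $\beta'=\Phi\tilde\beta$. Take the perturbation so small that (5.1) applies and $\beta'$ gives positive mass to both $U'$ and $U''$.

By (3.2) and (4.2), the quantity $\int m_\varphi(a,\cdot)\,d\sigma=\inf F_{\delta_a,\sigma}$ is unchanged when $\sigma$ is replaced by $\Phi\sigma$. The same holds in the other variable. Hence
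$$\iint m_\varphi\,d\alpha'\,d\beta'=\iint m_\varphi\,d\alpha\,d\tilde\beta=\inf F_{\alpha,\tilde\beta}=\inf F_{\alpha',\beta'}.$$
So the product coupling $\alpha'\otimes\beta'$ is optimal for the cost $m_\varphi$.

For small $s\in\mathbb R^3$ with $s_1+s_2+s_3=0$, let $\pi_s$ have density
$$1+\Big(\sum_l s_l\frac{\mathbf 1_{V_l}(v)}{\alpha'(V_l)}\Big)\Big(\frac{\mathbf 1_{U'}(u)}{\beta'(U')}-\frac{\mathbf 1_{U''}(u)}{\beta'(U'')}\Big)$$
with respect to $\alpha'\otimes\beta'$. This is a coupling of $\alpha'$ and $\beta'$. It is optimal, because $\frac12(\pi_s+\pi_{-s})$ is optimal.

Let $w_n(v,u)$ be a Borel choice of $1/n$-minimizer of $e_{v,u}$, and put $\sigma_n^s=(w_n)_\#\pi_s$. This is a minimizing sequence for $F_{\alpha',\beta'}$. By Lemma 3.1(3) it approaches $\Phi(\Lambda)$, which is a segment by Lemma 3.2.

Define the continuous affine map $L(\sigma)=(\int\chi_k\,d\sigma)_{k=1}^3$. By (5.1), $L(\sigma_n^s)-L(\sigma_n^0)=s$ for large $n$. Thus every small vector $s$ in a plane is a difference of two points of the compact segment $L(\Phi\Lambda)$. This is impossible. ∎

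**Proposition 5.2.** $\Phi(\Delta_2)=\Delta_2$.

*Proof.* Call $x\in X$ *good* if $d(x,\cdot)$ takes at most two values on $\operatorname{supp}\Phi\alpha$ for every $\alpha\in\Delta_2$. Call $x$ an *edge point* if some ball about $x$ is isometric to a connected subset of $\mathbb R$. The edge points form an open set.

*Step 1: every point is good or an edge point, and good points exist.* Suppose $x$ is not good, as witnessed by $\alpha$ with support $\{a_1,a_2\}$. Having at least three distance values persists under small changes of $x$ and $\alpha$. After moving $a_1$ slightly towards $x$ if necessary, we may assume that $g=f_{a_1a_2}$ has $g(x)\ne0$. Lemma 5.1 then shows that for every $\hat x$ near $x$, the value $g(\hat x)$ is attained nowhere else in $X$. By Lemma 2.1, $x$ is an edge point.

If no point were good, $X$ would be a connected metrizable $1$-manifold, possibly with boundary. It admits no injective continuous real function by Lemma 2.1, so it would be a circle. On a circle, a continuous real function attains every non-extreme value at least twice. This contradicts the preceding paragraph.

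*Step 2: moving triples.* A *triple* will mean three distinct points in $\operatorname{supp}\Phi\alpha$ for some $\alpha\in\Delta_2$. We must show that no triple exists.

Let $(v_1,v_2,v_3)$ be a triple, let $q\in X$ and let $0<\varepsilon<1$. Move each atom of $\alpha$ the fraction $\varepsilon$ of the way along a geodesic to $q$, obtaining $\tilde\alpha\in\Delta_2$. Then
$$W_p(\alpha,\tilde\alpha)=\varepsilon W_p(\alpha,\delta_q),\qquad W_p(\tilde\alpha,\delta_q)=(1-\varepsilon)W_p(\alpha,\delta_q).$$
So an optimal coupling of $\Phi\alpha$ and $\Phi\tilde\alpha$ gives integral zero to the nonnegative function
$$\varepsilon^{1-p}c(v,w)+(1-\varepsilon)^{1-p}c(w,q)-c(v,q).$$
This function therefore vanishes on the support of the coupling. Hence, for every $\delta>0$, there are $w_i\in\operatorname{supp}\Phi\tilde\alpha$ with
$$|d(v_i,w_i)-\varepsilon d(v_i,q)|<\delta,\qquad |d(w_i,q)-(1-\varepsilon)d(v_i,q)|<\delta.\tag{5.2}$$

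*Step 3: no triple contains an edge point.* Suppose $v_i$ is an edge point and $d(x,v_i)=d(x,v_j)$ for some $j\neq i$. Then $x\ne v_i$. In an arclength coordinate near $v_i$, the function $d(x,\cdot)$ is the minimum of at most two affine functions of slope $\pm1$. So $|d(x,w)-d(x,v_i)|=d(w,v_i)$ for all $w$ near $v_i$.

Apply (5.2) with $q=v_j$, with $\varepsilon$ small and $\delta$ much smaller. The new triple has $d(x,w_i)\ne d(x,w_j)$. Edge points remain edge points, and unequal distances from $x$ remain unequal. Thus any equality of distances that involves an edge point can be removed.

Now suppose $v_3$ is an edge point. Take $x=v_1$ if $v_1$ is good. Otherwise $v_1$ is an edge point, and we take any good point $x$. In both cases, every pair of the triple with equal distances from $x$ contains an edge point. After at most three moves we obtain a triple with three distinct distances from the good point $x$, a contradiction.

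*Step 4: no triple exists.* By Steps 1 and 3, every point of every triple is good. Measuring distances from each of its points shows that a triple $(v_i)$ is equilateral, say of side $L$.

Apply (5.2) with $q=v_1$, $\varepsilon=1/4$ and $\delta$ very small. The points $w_i$ are distinct, so they form a triple and $w_3$ is good. Up to errors less than $\delta$,
$$d(v_2,w_1)=L,\qquad d(v_2,w_2)=L/4,\qquad d(v_2,w_3)\ge3L/4.$$
Since $v_2$ is good, $d(v_2,w_3)=d(v_2,w_1)$. The distances from $w_3$ to $v_1,v_2,v_3$ are then within $\delta$ of $3L/4$, $L$ and $L/4$. This contradicts the goodness of $w_3$.

So $\Phi(\Delta_2)\subset\Delta_2$. The same argument applies to $\Phi^{-1}$. ∎

## 6. Comparing two product structures

Let $V$ be the real vector space spanned by the functions $f_{xo}$, $x\in X$, taken modulo constants. Its elements are the classes of $\sum\lambda_ic(x_i,\cdot)$ with $\sum\lambda_i=0$. Define
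$$\Big\langle\sum\lambda_ic(x_i,\cdot),\ \sum\mu_jc(y_j,\cdot)\Big\rangle=-\frac12\sum\lambda_i\mu_j\,c(x_i,y_j),\qquad Q(v)=\langle v,v\rangle.$$
The identity $\langle v,f_{xy}\rangle=-\frac12(v(x)-v(y))$ shows that this symmetric bilinear form is well defined and nondegenerate. It is usually indefinite.

Identify $x\in X$ with the class of $f_{xo}$. Then $X$ is a spanning subset of $V$, we have $o=0$, and
$$Q(x-y)=c(x,y).$$
Each function $\langle\cdot,v\rangle$ is continuous on $X$. Completeness and nondegeneracy therefore give:

> **(C)** If $(x_n)$ is a Cauchy sequence in $X$, $u\in V$, and $\langle x_n,v\rangle\to\langle u,v\rangle$ for all $v\in V$, then $u\in X$.

Write $[x,y;\lambda]=(1-\lambda)\delta_x+\lambda\delta_y$. By (4.2), $\Phi$ preserves the barycentre $x+\lambda(y-x)\in V$ of such a measure. It also preserves $E(\beta,\tilde\beta)=\iint c\,d\beta\,d\tilde\beta$.

Let $\beta=[x,y;\lambda]$ and $\tilde\beta=[\tilde x,\tilde y;\tilde\lambda]$, with $0<\lambda,\tilde\lambda\le\frac12$. Put $v=y-x$ and $\tilde v=\tilde y-\tilde x$. The coupling with mass $s\in[0,\min(\lambda,\tilde\lambda)]$ at $(y,\tilde y)$ costs
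$$E(\beta,\tilde\beta)-2(s-\lambda\tilde\lambda)\langle v,\tilde v\rangle.\tag{6.1}$$
Therefore $\Phi$ preserves
$$\tfrac12(E-T)(\beta,\tilde\beta)=\begin{cases}\big(\min(\lambda,\tilde\lambda)-\lambda\tilde\lambda\big)\langle v,\tilde v\rangle&\text{if }\langle v,\tilde v\rangle\ge0,\\ -\lambda\tilde\lambda\,\langle v,\tilde v\rangle&\text{if }\langle v,\tilde v\rangle\le0.\end{cases}\tag{6.2}$$

**Lemma 6.1.** *There is a linear bijection $R$ of $V$ that preserves the form and satisfies, with $S=I-R$,*
$$\Phi[x,y;\lambda]=\big[x+\lambda S(y-x),\ y+(1-\lambda)S(x-y);\ \lambda\big]\qquad(0<\lambda<\tfrac12).$$

*Proof.* On measures with exactly two atoms, the smaller weight $\lambda(\beta)$ is continuous. Near any such measure, $T(\beta,\tilde\beta)\ge k|\lambda(\beta)-\lambda(\tilde\beta)|$ for some $k>0$. Along a Lipschitz path of such measures, $\lambda$ is thus locally Hölder with exponent $p>1$, hence constant. Conversely, by Lemma 2.3, any two such measures with the same $\lambda$ are joined by a Lipschitz path of them.

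By Proposition 5.2, $\Phi$ therefore maps the measures with smaller weight $\lambda$ onto those with some smaller weight $\theta(\lambda)$. The map $\theta$ is a homeomorphism of $(0,\frac12]$, so it fixes $\frac12$.

Fix $\lambda<\frac12$ and put $\theta=\theta(\lambda)$. Define a bijection $G(x,y)=(x',y')$ of $X^2$ by
$$\Phi[x,y;\lambda]=[x',y';\theta].$$
It fixes the diagonal pointwise and is continuous off the diagonal. Consider the geodesic product metric
$$D_\lambda\big((x,y),(\tilde x,\tilde y)\big)=\big((1-\lambda)c(x,\tilde x)+\lambda c(y,\tilde y)\big)^{1/p}.$$
It agrees with $W_p$ near each off-diagonal point, and whenever one of its arguments lies on the diagonal. So $G:(X^2,D_\lambda)\to(X^2,D_\theta)$ is locally distance-preserving off the diagonal, and it preserves distances to diagonal points.

Join two points of $X^2$ by a geodesic. If the geodesic misses the diagonal, $G$ preserves its length. If it meets the diagonal, apply the triangle inequality at a meeting point. In either case $G$ does not increase the distance. The same holds for $G^{-1}$, so $G$ is an isometry between the two products.

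Put $v'=y'-x'$ and $\tilde v'=\tilde y'-\tilde x'$. Formula (6.1), with $s=\lambda$ on one side and $s=\theta$ on the other, gives
$$\lambda(1-\lambda)\langle v,\tilde v\rangle=\theta(1-\theta)\langle v',\tilde v'\rangle.$$
For $(\tilde x,\tilde y)=(y,x)$ with $x\ne y$, both sides are negative. Then (6.2) also gives $\lambda^2\langle v,\tilde v\rangle=\theta^2\langle v',\tilde v'\rangle$. Hence $\theta=\lambda$, and $\langle v,\tilde v\rangle=\langle v',\tilde v'\rangle$ for all pairs.

The vectors $v$ span $V$, and so do the vectors $v'$. By nondegeneracy, $v\mapsto v'$ extends to a well-defined linear bijection $R_\lambda$ that preserves the form.

It remains to see that $R_\lambda$ is independent of $\lambda$. For fixed pairs $(x,y)$ and $(\tilde x,\tilde y)$, the function $\langle R_\lambda v,R_{\tilde\lambda}\tilde v\rangle$ is continuous on $(0,\frac12)^2$. By (6.2), it vanishes at a given point if and only if $\langle v,\tilde v\rangle=0$. Its sign is therefore constant and equal to that of $\langle v,\tilde v\rangle$. Applying (6.2) again,
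$$\langle R_\lambda v,R_{\tilde\lambda}\tilde v\rangle=\langle v,\tilde v\rangle=\langle R_\lambda v,R_\lambda\tilde v\rangle.$$
So $R_\lambda=R_{\tilde\lambda}=:R$. The stated formula follows from $y'-x'=Rv$ and $x'+\lambda Rv=x+\lambda v$. ∎

In particular,
$$x+tS(y-x)\in X\qquad\text{for all }x,y\in X\text{ and }t\in[0,1].\tag{6.3}$$
Lemma 6.1 gives this for $t\notin\{0,\frac12,1\}$. The remaining values follow from (C), since the cost between the points with parameters $t$ and $t'$ is $(t-t')^2Q(S(y-x))$.

**Lemma 6.2.** *If $p\ne2$, then $R=I$.*

*Proof.* Suppose $S(y-x)\ne0$. Fix $\lambda\in(0,\frac12)$ and put $u=x+\lambda S(y-x)\neq x$. By (6.3), $\bar u=\frac12(x+u)$ lies in $X$. We have $c(x,\bar u)=c(\bar u,u)=\frac14c(x,u)$, so the triangle inequality forces $p\ge2$.

Let $m$ be a metric midpoint of $x$ and $y$. The isometry $G$ sends $(x,m)$ to a midpoint of $(x,x)$ and $G(x,y)$. In an $\ell^p$ product with $1<p<\infty$, the coordinates of a midpoint are midpoints. So $n=x+\lambda S(m-x)$ is a metric midpoint of $x$ and $u$. The parallelogram identity for $Q$ gives
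$$0\le c(n,\bar u)=\tfrac12c(n,x)+\tfrac12c(n,u)-\tfrac14c(x,u)=\big(2^{-p}-\tfrac14\big)c(x,u).$$
Hence $p\le2$, and so $p=2$. ∎

**Lemma 6.3.** *Let $p=2$. Put*
$$H=\{w\in V:X+\mathbb Rw\subset X\},\qquad Z=X\cap H^\perp.$$
*Then $H$ is a Hilbert space, $X=H\times Z$, and $Z$ has no line factor. The map $R$ restricts to an orthogonal transformation of $H$ and fixes $Z$ pointwise.*

*Proof.* The set $H$ is a linear subspace contained in $X$, so $Q$ is positive definite on it. Suppose $w_n\in H$ converges to $w\in X$. Then each sequence $x+tw_n$ is Cauchy, and (C) gives $w\in H$. Thus $H$ is a Hilbert space.

For $x\in X$ and $w\in H$ we have $Q(x+tw)\ge0$ for all real $t$. Hence $\langle x,w\rangle^2\le Q(x)Q(w)$. By the Riesz representation theorem, $x=h+z$ for unique $h\in H$ and $z\in Z$. This is an isometric decomposition $X=H\times Z$.

In any splitting $X=\mathbb R\times X'$, the vector $(r+t,x')-(r,x')\in V$ is the class of the function $(s,y')\mapsto-2ts$. It is linear in $t$ and independent of $(r,x')$, so it belongs to $H$. A line factor of $Z$ would therefore give a nonzero vector in $H\cap H^\perp=0$. So $Z$ has no line factor, and $X=H\times Z$ is the decomposition of the introduction.

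By (6.3) with $t=1$, the map
$$J_x(y)=x+R(y-x)=y+S(x-y)$$
sends $X$ into $X$. The same statement for $\Phi^{-1}$, whose linear map is $R^{-1}$, shows that $J_x$ is a bijection of $X$. In particular $R=J_o$ preserves $X$, and hence preserves $H$ and $H^\perp$.

The composition $J_xJ_o^{-1}$ is translation by $Sx$. So $X+Sx=X$ for every $x\in X$. By (6.3), $tSx\in X$ for $t\in[0,1]$, and therefore $X+tS^2x=X$ for these $t$. It follows that $S^2x\in H$.

For $z\in Z$ we obtain $S^2z\in H\cap H^\perp=0$. Thus
$$Q(Sz)=\langle(I-R^{-1})Sz,z\rangle=-\langle R^{-1}S^2z,z\rangle=0.$$
Since $Sz\in X$, this says $d(Sz,o)=0$. Hence $Rz=z$. ∎

## 7. End of the proof

**Lemma 7.1.** *An isometry $\Psi$ of $\mathcal W_p(X)$ that fixes $\Delta_2$ pointwise is the identity.*

*Proof.* Let $\mu$ be finitely supported and put $\nu=\Psi\mu$. By density, it suffices to prove $\nu=\mu$.

For any measure $\sigma$ and $\lambda\in[0,1]$,
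$$T(\sigma,[y,x;\lambda])=\int c(y,\cdot)\,d\sigma+\int_0^\lambda q(s)\,ds,$$
where $q$ is the quantile function of $(f_{xy})_\#\sigma$. Indeed, it is optimal to send to $x$ the mass $\lambda$ on which $f_{xy}$ is smallest. Therefore
$$(f_{xy})_\#\mu=(f_{xy})_\#\nu\qquad\text{for all }x,y\in X.\tag{7.1}$$

If $x\in\operatorname{supp}\nu$, then $-c(x,o)=f_{xo}(x)$ belongs to $f_{xo}(\operatorname{supp}\mu)$. Hence $c(x,o)\le\max_{\operatorname{supp}\mu}c(o,\cdot)$. So $\nu$ has bounded support.

Suppose $\zeta=\mu-\nu\ne0$. Let $K$ be the support of $|\zeta|$ and let $L=\operatorname{diam}K$. The positive part $\zeta_+$ is finitely supported, and $\zeta_-$ gives no mass to its atoms. So there is $r>0$ such that every Borel set of diameter at most $2r$ that contains an atom of $\zeta_+$ has positive $\zeta$-measure.

Choose $x,y\in K$ with $c(x,y)>L^p-r^p$, and put
$$U=\{w\in K:f_{xy}(w)<r^p-L^p\}.$$
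This is a relatively open neighbourhood of $x$ in $K$, and it is contained in $B(x,r)$. If $U$ contains an atom of $\zeta_+$, then $\zeta(U)>0$. Otherwise $\zeta(U)=-|\zeta|(U)<0$. Both alternatives contradict (7.1). ∎

**Proof of Theorem A.** By Proposition 4.2 we may assume that $\Phi$ fixes all Dirac masses.

If $p\ne2$, Lemmas 6.1 and 6.2 and continuity show that $\Phi$ fixes $\Delta_2$ pointwise. If $p=2$, Lemmas 6.1 and 6.3 and continuity show that $\Phi$ agrees on $\Delta_2$ with $\Phi_{R|_H}$. In both cases Lemma 7.1 finishes the proof.

The orthogonal map is unique, because it can be read off from the images of two-point measures with unequal weights. ∎

**Proof of Corollary B.** Theorem A covers all cases except intervals.

For intervals, (1) and (3) are known. The space $\mathcal W_p$ is rigid over compact intervals for $p>1$ and over $\mathbb R$ for $p\ne2$ [GTV1], and over the ray for all $p$ [CGKS]. The space $\mathcal W_2(\mathbb R)$ has exotic isometries, and all its isometries preserve Dirac masses [K].

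For (2), it remains to distinguish intervals from one another. The diameter of $\mathcal W_p(X)$ equals that of $X$. The space $\mathcal W_p(\mathbb R)$ contains a line. The space $\mathcal W_p([0,\infty))$ does not, because it embeds isometrically in the positive cone of the strictly convex space $L^p(0,1)$. ∎
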